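\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathcal H}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\db}{\bar\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\vs}{\varsigma}
\newcommand{\vt}{\vartheta}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\title{Quantitative P\'olya inequalities\\ for simply connected planar domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
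\begin{document}
\maketitle

\begin{abstract}
We prove that the Dirichlet and Neumann P\'olya inequalities hold on
simply connected planar domains with a correction proportional to the
area lying within one wavelength of the boundary. The constant is
absolute and every energy is covered. No boundary regularity is
assumed, beyond discreteness of the Neumann spectrum. In particular,
$|\Omega|\lambda_k\ge4\pi k+c\sqrt k$ and
$|\Omega|\mu_k\le4\pi k-c\sqrt k$ for all $k\ge1$, and the order
$\sqrt k$ is optimal. For annular sectors, a fixed fraction of the
full perimeter term is valid throughout the spectrum, for all radii
and apertures.
\end{abstract}

\section{Introduction and main results}\label{sec:intro}

The area of a membrane determines the leading growth of its
frequencies, and its boundary determines the next term. We study how
much of this boundary effect is present at every frequency.

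For a planar domain $\Omega$, denote the Dirichlet eigenvalues and,
when the spectrum is discrete, the Neumann eigenvalues by
\[
 0<\lambda_1\le\lambda_2\le\cdots,\qquad 0=\mu_0<\mu_1\le\mu_2\le\cdots.
\]
Put $N^{\mathrm D}_\Omega(E)=\#\{k\ge1:\lambda_k\le E\}$ and
$N^<_\Omega(E)=\#\{k\ge0:\mu_k<E\}$. P\'olya's conjecture is the
assertion
\[
 |\Omega|\mu_k\le4\pi k\le|\Omega|\lambda_k,\qquad k\ge1.
\]
The tiling case is due to P\'olya~\cite{Polya} and
Kellner~\cite{Kellner}. Disks and circular sectors were settled by
Filonov, Levitin, Polterovich, and Sher~\cite{FLPS}. Averaged forms of
the conjecture hold on general domains~\cite{Laptev}, and the Dirichlet
averages admit boundary corrections~\cite{KVW,GLW}.

Tang and Wang proved the strict Dirichlet inequality on all bounded
simply connected domains~\cite{TWD}, and the strict Neumann inequality
when the boundary is also Lipschitz~\cite{TWN}. Their remainders are
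expressed through a unitary boundary transport. Baur~\cite{Baur} turned
the Dirichlet estimate into an exact formula for rectifiable Jordan
domains. For smooth $\Omega$, a Dirichlet square-root correction with
a constant depending on $\Omega$ is given in~\cite[Remark~1.4]{TWD}.

The natural size of a correction comes from the two-term Weyl law
\begin{equation}\label{eq:weyl}
 N^{\mathrm D}_\Omega(E),\ N^<_\Omega(E)
 =\frac{|\Omega|}{4\pi}E\mp\frac{|\partial\Omega|}{4\pi}\sqrt E+o(\sqrt E);
\end{equation}
see~\cite{Ivrii,IvriiPlane} for smooth domains. Throughout, upper
signs refer to Dirichlet conditions and lower signs to Neumann
conditions. For the annular sector
$S=\{se^{i\theta}:r<s<R,\ 0<\theta<\beta\}$, with $0<\beta\le2\pi$, Dai and
Sun~\cite[Theorems~1.1 and~1.2]{DS} proved
\begin{equation}\label{eq:DS}
 N^{\mathrm D}_S(E)\le\frac{|S|}{4\pi}\bigl(E-a_{\mathrm D}\sqrt E\bigr)_+,
 \qquad
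 N^<_S(E)>\frac{|S|}{4\pi}\bigl(E+a_{\mathrm N}\sqrt E\bigr)
\end{equation}
for all $E>0$, with explicit positive coefficients depending on $r$ and $R$.

We obtain corrections for all simply connected domains with a single
constant. In this generality the perimeter has to be replaced, since
fine oscillations of the boundary can increase it arbitrarily while
hardly moving a given eigenvalue. We use the area of the boundary layer,
\[
 A_\Omega(t)=|\{x\in\Omega:\dist(x,\partial\Omega)<t\}|.
\]
For a smooth domain, $EA_\Omega(E^{-1/2})\sim|\partial\Omega|\sqrt E$.
There is an absolute constant $c_0\in(0,1]$ for which the following
two theorems hold.

\begin{theorem}[Dirichlet correction]\label{thm:D}
Let $\Omega\subset\R^2$ be a simply connected domain of finite area.
For every $E>0$,
\[
 N^{\mathrm D}_\Omega(E)\le\frac E{4\pi}\Bigl(|\Omega|-c_0A_\Omega(E^{-1/2})\Bigr).
\]
For every $k\ge1$,
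\[
 |\Omega|\lambda_k\ge4\pi k+c_0\sqrt k.
\]
\end{theorem}

\begin{theorem}[Neumann correction]\label{thm:N}
Let $\Omega\subset\R^2$ be a simply connected domain of finite area
for which $H^1(\Omega)\subset L^2(\Omega)$ is compact. For every $E>0$,
\[
 N^<_\Omega(E)\ge\frac E{4\pi}\Bigl(|\Omega|+c_0A_\Omega(E^{-1/2})\Bigr).
\]
For every $k\ge1$,
\[
 |\Omega|\mu_k\le4\pi k-c_0\sqrt k.
\]
\end{theorem}

A rough boundary gives a larger correction. If $A_\Omega(t)$ is of
order $t^{2-s}$, as for a snowflake with boundary dimension $s$, the
correction is of order $E^{s/2}$. For sectors we obtain the following.

\begin{corollary}[Annular sectors]\label{cor:sector}
There is an absolute constant $c_1>0$ such that \eqref{eq:DS} holds
for every annular sector and every $E>0$ with
\[
 a_{\mathrm D}=a_{\mathrm N}=c_1\frac P{|S|}
 =c_1\Bigl(\frac2{R-r}+\frac4{\beta(R+r)}\Bigr),
 \qquad P=\beta(R+r)+2(R-r).
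\]
\end{corollary}

This determines the best coefficients in \eqref{eq:DS} up to an
absolute factor, including the contribution of the radial sides. Our
constants come from a compactness argument. Unlike those
of~\cite{DS}, they are not given numerically.

We take from Tang and Wang the sequence $u,\partial u,\partial^2u,\dots$
of a Helmholtz solution, its unitary transport, and its Neumann
normalization. Their theorems are not used. An index argument converts
near equality in P\'olya's inequality into a vector-valued approximate
solution whose derivatives are orthonormal at every boundary point.
This step is related to the count of negative Pauli eigenvalues
in~\cite{Pauli}. At the wavelength scale, such approximate solutions
converge to an exact one. Its derivatives satisfy a linear relation
governed by a Schwarz function of the limit domain, in the spirit of
the reflection theory in~\cite{Vekua,Shapiro}. Transporting the
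relation along a chord contradicts orthonormality at the end of the chord.

Section~\ref{sec:prelim} contains the reduction to smooth domains and
the transport formulas. Sections~\ref{sec:index} and~\ref{sec:bounds}
construct and estimate the approximate solutions.
Sections~\ref{sec:limit} and~\ref{sec:relation} pass to the limit and
complete the proof. Section~\ref{sec:sector} treats sectors and
optimality, and Section~\ref{sec:products} treats products. The
estimates for the chord operators are proved in
Appendix~\ref{sec:appendix}.

\section{Preliminaries and derivative sequences}\label{sec:prelim}

We identify $x=(x_1,x_2)$ with $x_1+ix_2$ and write
$\partial=(\partial_1-i\partial_2)/2$, so that $\Delta=4\partial\db$.
Inner products are linear in the first variable. Constants $c,C>0$ do
not depend on the domain unless this is indicated.

\subsection{Reduction to one energy and a smooth boundary}

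Let $\Omega$ be a smooth bounded simply connected domain, and fix one
of the two boundary conditions. Suppose that $4$ is not an eigenvalue,
and let $N$ be the number of eigenvalues below $4$. Define
\[
 D=\pm\Bigl(\frac{|\Omega|}\pi-N\Bigr),\qquad
 d(x)=\dist(x,\C\setminus\Omega),\qquad
 \vt=(1+\kappa d)^{-3},\qquad M=\int_\Omega\vt^2.
\]
The absolute constant $\kappa\in(0,1]$ is fixed in
Section~\ref{sec:bounds}. Sets such as $\{d<t\}$ are taken inside $\Omega$.
Both main theorems follow from the next estimate, whose proof ends in
Section~\ref{sec:relation}.

\begin{proposition}\label{prop:main}
There is an absolute constant $\eta_0>0$ such that $D\ge\eta_0M$.
\end{proposition}

\begin{proof}[Proof of Theorems~\ref{thm:D} and~\ref{thm:N}]
Let $F$ map the unit disk $\mathbb D$ conformally onto $\Omega$, and put
$\Omega^r=F(r\mathbb D)$. Then $|\Omega^r|\to|\Omega|$ as $r\uparrow1$, and
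$A_{\Omega^r}(t)\ge A_\Omega(t)-|\Omega\setminus\Omega^r|$. The
Dirichlet eigenvalues converge by exhaustion.

The Neumann eigenvalues of $\Omega^r$ belong to the quotient
$\int_{\mathbb D}|\nabla v|^2/\int_{\mathbb D}|v|^2J_r$, where
$J_r(z)=r^2|F'(rz)|^2$. The compact embedding gives a Poincar\'e
inequality on $\Omega$, so $F$ identifies $H^1(\Omega)$ with
$H^1(\mathbb D)$. It also gives
$\int_{|z|>s}|v|^2J_1\le o(1)\|v\|_{H^1}^2$ as $s\uparrow1$. By
subharmonicity, $J_r$ is at most a Poisson average of rotations of
$J_1$, so the same bound holds for $J_r$ uniformly in $r$. Hence the
denominators converge in norm as forms on $H^1(\mathbb D)$, and the
eigenvalues converge.

Take $r_j\uparrow1$ and an energy $E'\le4E$ outside the spectra of all
the $\Omega^{r_j}$, with $\pm(E'-E)>0$. Since $M\ge2^{-6}A_\Omega(1)$ in
Proposition~\ref{prop:main}, scaling shows that the count for
$\Omega^{r_j}$ at $E'$ differs from its area term, in the required
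direction, by at least $2^{-8}\eta_0E'A_{\Omega^{r_j}}(E^{-1/2})$. Let
$j\to\infty$ and then $E'\to E$. This proves both counting inequalities.

The open $t$-neighborhood of $\{d\ge t\}$ lies in $\Omega$. The
Brunn--Minkowski inequality therefore gives
$A_\Omega(t)\ge\min\{|\Omega|,t\sqrt{\pi|\Omega|}\}$. With $X=|\Omega|\lambda_k$
or $X=|\Omega|\mu_k$, we obtain
\[
 \pm(X-4\pi k)\ge c_0\min\{X,\sqrt{\pi X}\}.
\]
This proves the eigenvalue bounds if $X\ge\pi k$. The case $X<\pi k$
can occur only for Neumann conditions, and then the bound is trivial.
\end{proof}

\subsection{Circles and boundary layers}

Every circle centered at a point $b\notin\Omega$ meets the complement
of $\Omega$. Integration along these circles gives, for
$v\in H^1_0(\Omega)$ extended by zero,
\begin{equation}\label{eq:circle}
 \int_{B(b,t)}|v|^2\le Ct^2\int_{B(b,t)}|\nabla v|^2,\qquad
 \int_{\{d<t\}}|v|^2\le Ct^2\int_{\{d<2t\}}|\nabla v|^2.
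\end{equation}
The second inequality follows from the first by summing over a maximal
$t$-separated subset of $\partial\Omega$.

For $t\ge1$, take a maximal $4t$-separated subset of $\{1/2\le d<t\}$.
Within distance $t$ of each of its points is the center of a disk of
radius $1/2$ contained in $\{d<1\}$, and these disks are disjoint. Thus
$A_\Omega(t)\le Ct^2A_\Omega(1)$, and consequently
\begin{equation}\label{eq:M}
 cA_\Omega(1)\le M\le CA_\Omega(1).
\end{equation}

\subsection{Fields and transport along chords}

If $\Delta u+4u=0$, the derivatives $u_n=\partial^nu$ satisfy
\begin{equation}\label{eq:ladder}
 \partial u_n=u_{n+1},\qquad\db u_n=-u_{n-1}.
\end{equation}
The second formula also defines $u_{-1}$.

Let $\HH$ be an infinite-dimensional separable Hilbert space. A
\emph{field of order $m$} is a sequence $\Psi_n\in H^1(\Omega;\HH)$,
$n\ge0$, with $\Psi_n=0$ for $n>m$ and
\begin{equation}\label{eq:gram}
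 \bigl(\langle\Psi_n,\Psi_k\rangle\bigr)_{0\le n,k\le m}
 =\operatorname{diag}(\gamma,1,\dots,1)\quad\text{a.e. on }\partial\Omega.
\end{equation}
Here $\gamma=0$ for Dirichlet and $\gamma=2$ for Neumann conditions.
Write $u=\Psi_0$. The failure of \eqref{eq:ladder} is measured by
$\sigma_0=\partial u-\Psi_1$ and by the sequences $\sigma=(\sigma_n)_{n\ge1}$,
$\tau=(\tau_n)_{n\ge1}$, where
\begin{equation}\label{eq:residual}
 \sigma_n=\partial_1\Psi_n-\Psi_{n+1}+\Psi_{n-1},\qquad
 \tau_n=-i\partial_2\Psi_n-\Psi_{n+1}-\Psi_{n-1}.
\end{equation}
The space $\ell^2$ is indexed by $n\ge1$, and $\Lambda$ is
multiplication by $n$. For $g\in\ell^2$ put
$[\Psi,g]=\sum_{n\ge1}\bar g_n\Psi_n\in\HH$. Operators on scalar
functions act on $\HH$-valued functions componentwise.

For a smooth $2\pi$-periodic function $f$ and $n\in\mathbb Z$, set
\[
 h^f_n(x)=\frac1{2\pi}\int_0^{2\pi}f(\alpha)(ie^{-i\alpha})^n
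 e^{2i(x_1\cos\alpha+x_2\sin\alpha)}\dd\alpha.
\]
These functions satisfy \eqref{eq:ladder}. If $f$ is odd, $h_0^f$
vanishes on the real axis. Then $g^f(s)=(h_n^f(s))_{n\ge1}$ has
constant norm, and a telescoping sum gives
\begin{equation}\label{eq:horizontal}
 \partial_s[\Psi(y+s),g^f(s)]=-\overline{g_1^f(s)}\,u(y+s)+[\sigma(y+s),g^f(s)].
\end{equation}

Put $r_1=19/10$ and $r_2=9/10$, so that $r_1^2+r_2^2>4$. Fix even
functions $p_1\in C_c^\infty(-2,2)$ and $p_2\in C_c^\infty(-1,1)$ with
$0\le p_j\le1$ and $p_j=1$ on $[-r_j,r_j]$. Let
\[
 f_1=\sgn(\sin\alpha)\,p_1(2\cos\alpha),\qquad
 f_2=\sgn(\cos\alpha)\,p_2(2\sin\alpha).
\]
The function $h_0^{f_2}$ vanishes on the imaginary axis. Hence
$\tilde g(t)=(h_n^{f_2}(it))_{n\ge1}$ has constant norm, and
\begin{equation}\label{eq:vertical}
 \partial_t[\Psi(y+it),\tilde g(t)]
 =i\,\overline{\tilde g_1(t)}\,u(y+it)+i[\tau(y+it),\tilde g(t)].
\end{equation}
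A change of variable shows that $g_1^{f_1}=\check p_1$ and
$\tilde g_1=i\check p_2$, where
$\check p(s)=(2\pi)^{-1}\int p(\xi)e^{is\xi}\dd\xi$.

For $y\in\Omega$ and $\vs\in\{1,-1\}$, let $H_\vs(y)$ and $V_\vs(y)$ be
the maximal segments in $\Omega$ that start at $y$ in the directions
$\vs$ and $i\vs$. Define operators from $L^2(\Omega;\ell^2)$ to $L^2(\Omega)$ by
\begin{align*}
 (R_{f,\vs}\sigma)(y)&=\vt(y)\int_{y+s\in H_\vs(y)}[\sigma(y+s),g^f(s)]\dd s,\\
 (T\tau)(y)&=\vt(y)\int_{y+it\in V_1(y)\cup V_{-1}(y)}[\tau(y+it),\tilde g(t)]\dd t.
\end{align*}
Put $R=R_{f_1,1}+R_{f_1,-1}$. Let $\mathcal F$ be the space of smooth
odd $f$ that vanish where $|\sin\alpha|<1/2$.

\begin{lemma}[Chord operators]\label{lem:chord}
\leavevmode
\begin{enumerate}
\item[(a)] For $f\in\mathcal F\cup\{f_1\}$, the function $g_1^f$
decreases rapidly, $|\Lambda g^f(s)|\le C_f(1+|s|)$,
$\|R_{f,\vs}\Lambda^{-2}\|\le C_f$, and $\|R_{f,\vs}\Lambda\|\le C_fC_\Omega$.
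Also $\|T\Lambda^{-2}\|\le C$ and $\|T\Lambda\|\le C_\Omega$.
\item[(b)] For $f\in\mathcal F$, $\|R_{f,\vs}T^*\|\le C_f$.
\item[(c)] The operator $RT^*$ is compact, and its singular values
satisfy $s_j(RT^*)\le C(1+M/j)$ for $j\ge1$.
\end{enumerate}
\end{lemma}

The proof is in Appendix~\ref{sec:appendix}.

\section{An index bound and the construction of fields}\label{sec:index}

Let $q(u,v)=\int_\Omega(\langle\nabla u,\nabla v\rangle-4\langle u,v\rangle)$
and $q(u)=q(u,u)$. For Dirichlet conditions, let $X$ be the span of the
eigenfunctions below $4$. For Neumann conditions, let $X$ be the
orthogonal complement of that span in $H^1(\Omega)$. In both cases
$\mp q$ is coercive on $X$.

The next proposition produces a field whose residuals are controlled
by $D$. The operator $\mathcal A$ lets us trade accuracy in the
vertical equation for accuracy in the horizontal one.

\begin{proposition}\label{prop:field}
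Let $\mathcal A\ge0$ be a bounded operator on $L^2(\Omega;\ell^2)$, let
$Y$ be a subspace of dimension at most $\rho<\infty$, and let
$\delta>0$. There are fields of arbitrarily large order with the
following properties. The components of $u$ lie in $X$, and
$\sigma_0=0$ in the Neumann case. For some
$\tau^\circ\in Y^\perp\otimes\HH$,
\begin{gather}
 \langle\mathcal A\tau^\circ,\tau^\circ\rangle+\|\sigma_0\|^2+\tfrac14|q(u)|
 \le2\pi(D+\rho)+\delta,\label{eq:energy}\\
 \|\Lambda^{-1}(\tau-\tau^\circ)\|
 +\|\Lambda^{-1}(\sigma\mp\mathcal A\tau^\circ)\|\le\delta.\label{eq:close}
\end{gather}
\end{proposition}

\begin{proof}
Fix $\eps>0$. In this proof, constants may depend on $\Omega$,
$\mathcal A$, and $\eps$.

\emph{The boundary form.}
Put $a_n=(1-n/m)^{1/2}$. For scalar functions
$u=\Psi_0,\Psi_1,\dots,\Psi_m\in H^1(\Omega)$, define
\[
 \Phi_n=\partial\Psi_n-a_n\Psi_{n+1},\qquad
 \Phi'_n=\db\Psi_n+a_{n-1}\Psi_{n-1}\qquad(1\le n\le m),
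\]
and $v=(\sum_{n\ge1}|\Psi_n|^2)^{1/2}$. Expand the squares, and use
$a_{n-1}^2-a_n^2=1/m$ and
$\|\partial\Psi_n\|^2-\|\db\Psi_n\|^2=\frac12\oint\Im(\bar\Psi_n\dd\Psi_n)$.
The mixed terms combine into $-2a_n\Re\partial(\Psi_n\bar\Psi_{n+1})$, and we get
\begin{equation}\label{eq:identity}
 \|\sigma_0\|^2+\|\Phi\|^2-\|\Phi'\|^2=\tfrac14q(u)+\tfrac1m\|v\|^2+\tfrac12b_0,
\end{equation}
where, with $\nu$ the outward normal regarded as a complex number,
\[
 b_0=\oint\Im\Bigl(\tfrac12\bar u\dd u+\sum_{n=1}^m\bar\Psi_n\dd\Psi_n\Bigr)
 -2\sum_{n=0}^{m-1}a_n\Re\oint\bar\nu\,\Psi_n\bar\Psi_{n+1}\dd s.
\]

Let $P_m$ project onto the first $m$ coordinates of $\ell^2$, and put
$\mathcal A_\eps=\eps+P_m\mathcal AP_m$ on its range. Write
$\sigma^\circ=\Phi+\Phi'$ and $\tau^\circ=\Phi-\Phi'$. Let $\mathcal V$
be the closed subspace of $H^1(\Omega;\C^{m+1})$ defined by
\begin{equation}\label{eq:V}
 u\in X,\qquad\sigma^\circ=\pm\mathcal A_\eps\tau^\circ,\qquad
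 \tau^\circ\perp Y,\qquad\sigma_0=0\ \text{in the Neumann case}.
\end{equation}
On $\mathcal V$ consider the nonnegative quadratic form
\[
 \mathfrak e=\langle\mathcal A_\eps\tau^\circ,\tau^\circ\rangle
 +\|\sigma_0\|^2+\tfrac14|q(u)|.
\]
By \eqref{eq:identity}, $\pm(b_0+\frac2m\|v\|^2)=2\mathfrak e$.

We have
$\partial v^2=\sum_n(\Phi_n\bar\Psi_n+\Psi_n\bar\Phi_n')-\Psi_1\bar u$.
Hence $\|\nabla v\|^2\le C\mathfrak e$, with $C$ independent of $m$.
The Poincar\'e and trace inequalities give
\begin{equation}\label{eq:mean}
 \Bigl|\|v\|^2-\frac{|\Omega|}{|\partial\Omega|}\oint v^2\Bigr|
 \le\eps\frac{|\Omega|}{|\partial\Omega|}\oint v^2+C\mathfrak e.
\end{equation}
For large $m$ it follows that
\begin{equation}\label{eq:b}
 \pm b\ge\mathfrak e\ \text{ on }\mathcal V,\qquad
 b:=b_0+\frac{2(1\pm\eps)|\Omega|}{m|\partial\Omega|}\oint v^2.
\end{equation}

\emph{The index bound.}
Let $\psi=(\Psi_1,\dots,\Psi_m)$ in the Dirichlet case and
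$\psi=(u/\sqrt2,\Psi_1,\dots,\Psi_m)$ in the Neumann case. We claim
that, for every bounded Hermitian matrix function $W$ on $\partial\Omega$,
\begin{equation}\label{eq:claim}
 \oint\langle W\psi,\psi\rangle\le\mathfrak e\ \text{ on }\mathcal V
 \quad\Longrightarrow\quad\oint\tr W\le2\pi(D+\rho)+2\eps|\Omega|.
\end{equation}
Parametrize $\partial\Omega$ by $t\in[0,2\pi]$ through a Riemann map. Then
\begin{equation}\label{eq:form}
 b\mp\oint\langle W\psi,\psi\rangle
 =\int_0^{2\pi}\langle-i\psi'+Q\psi,\psi\rangle\dd t,
\end{equation}
where $Q$ is bounded and Hermitian, and
$\int\tr Q\dd t=2(1\pm\eps)|\Omega|\mp\oint\tr W$.
By Floquet's theorem there is a Lipschitz unitary loop $\Gamma$ with
$\Gamma^*(-i\partial_t+Q)\Gamma=-i\partial_t+Q_0$, where $Q_0$ is
constant and $0\le\pm Q_0<1$. Let $\mathfrak n$ be the winding number of
$\det\Gamma$. Taking traces gives $\int\tr Q\dd t+2\pi\mathfrak n=2\pi\tr Q_0$, so
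\begin{equation}\label{eq:winding}
 \mp2\pi\mathfrak n\le\pm2|\Omega|+2\eps|\Omega|-\oint\tr W.
\end{equation}

Let $\mathcal V'$ consist of the $\psi\in H^1$ for which $\Gamma^*\psi$
has only strictly negative frequencies on the boundary in the Dirichlet
case, and only strictly positive ones in the Neumann case. On
$\mathcal V'$ the form \eqref{eq:form} has the strict sign $\mp$ unless
$\psi$ has zero trace. On $\mathcal V$ it has the weak sign $\pm$. If
$\Psi\in\mathcal V$ and $\psi\in\mathcal V'$, the trace therefore
vanishes. Then $\mathfrak e=0$ by \eqref{eq:b}, so $u=0$ and
$\nabla v=0$, and hence $\Psi=0$.

We now count the solutions of this problem. The map $\db:H^1\to L^2$ is
onto, and the traces of its kernel are the elements of $H^{1/2}$ with
nonnegative frequencies. In the Dirichlet case, its restriction to
$\mathcal V'$ thus has the index of the Toeplitz operator with symbol
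$\Gamma^*$, which is $\mathfrak n$~\cite{BS}. In the Neumann case,
$\partial$ on $\mathcal V'$ has index $-\mathfrak n$ for the same reason.

The equation $\sigma^\circ=\pm\mathcal A_\eps\tau^\circ$ reads
$\Phi'=\mathcal C\Phi$ or $\Phi=\mathcal C\Phi'$, respectively, where
$\mathcal C=(\mathcal A_\eps-1)(\mathcal A_\eps+1)^{-1}$ has norm less
than one. In the Neumann case, include the equation $\sigma_0=0$ by
extending $\mathcal C$ by zero. Up to compact terms, the equations are
then given by $\db-\mathcal C\partial$ or $\partial-\mathcal C\db$. The
sign of \eqref{eq:form} on $\mathcal V'$ implies
\[
 \pm\bigl(\|\partial\psi\|^2-\|\db\psi\|^2\bigr)\le C_Q\|\psi\|^2_{L^2(\partial\Omega)}.
\]
So these operators control the $H^1$ norm on $\mathcal V'$ up to a
compact term. The same holds with $s\mathcal C$, $0\le s\le1$, in place
of $\mathcal C$. The semi-Fredholm index is constant along this
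homotopy, and equals $\pm\mathfrak n$.

The condition $u\in X$ adds $N$ unknowns in the Dirichlet case and $N$
constraints in the Neumann case. The condition $\tau^\circ\perp Y$ adds
at most $\rho$ constraints. Since only the zero solution exists,
$\pm\mathfrak n\pm N-\rho\le0$. Together with \eqref{eq:winding}, this
proves \eqref{eq:claim}.

\emph{Separation.}
Put $B=2\pi(D+\rho)+3\eps|\Omega|$, which is positive by
\eqref{eq:claim} with $W=0$. Consider the matrix functions
$\sum_j\psi^j(\psi^j)^*\in L^1(\partial\Omega)$ formed from sequences
$\Psi^j\in\mathcal V$ with $\sum_j\mathfrak e(\Psi^j)\le B$. They form a
convex set containing zero. This set is closed. Indeed,
$\mathfrak e+\oint|\psi|^2$ is equivalent to the squared $H^1$ norm on
$\mathcal V$, a bounded sequence of positive trace-class operators on
$\mathcal V$ has a weak-$*$ limit point, and the trace map into
$L^2(\partial\Omega)$ is compact.

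If the identity matrix were outside this set, the Hahn--Banach theorem
would give a $W$ with $\oint\tr W>B$ and with
$\oint\langle W\psi,\psi\rangle\le B$ whenever $\mathfrak e\le B$. This
contradicts \eqref{eq:claim}. Thus some sequence $(\Psi^j)$ gives the
identity. Regard it as one $\HH$-valued function. It satisfies
\eqref{eq:gram}, \eqref{eq:V}, and $\mathfrak e\le B$.

Finally, $1-a_n\le n/m$, and summing \eqref{eq:mean} over $j$ gives
$\sum_{n\ge0}\|\Psi_n\|^2\le Cm$. Hence
$\|\Lambda^{-1}(\sigma-\sigma^\circ)\|+\|\Lambda^{-1}(\tau-\tau^\circ)\|\le Cm^{-1/2}$.
Also
$\|\Lambda^{-1}(\mathcal A_\eps-\mathcal A)\tau^\circ\|\le\sqrt{\eps B}+C/m$.
Choose $\eps$ small and then $m$ large.
\end{proof}

\section{Estimates near equality}\label{sec:bounds}

Throughout this section, assume that $D\le\eta M$ with $0<\eta\le1$.

\subsection{Small residuals and bounded amplitude}

For a field, let $\tilde u$ be the element of the form domain with
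$q(u,v)=\langle\tilde u,v\rangle_{H^1}$ for all $v$ in that domain. Set
\[
 e^2=|\Lambda^{-2}\sigma|^2+|\Lambda^{-2}\tau|^2+|\sigma_0|^2
 +|\tilde u|^2+|\nabla\tilde u|^2.
\]

\begin{proposition}\label{prop:bounds}
There is a field of order $m\ge1/\eta$, with $\sigma_0=0$ in the
Neumann case, such that
\begin{equation}\label{eq:bounds}
 \int_\Omega\vt^2e^2\le C\eta M,\qquad
 \int_\Omega\vt^2\bigl(|u|^2+|\nabla u|^2\bigr)\le CM.
\end{equation}
For $f\in\mathcal F$, both values of $\vs$, and almost every $y\in\Omega$,
\begin{equation}\label{eq:ray}
 |[\Psi(y),g^f(0)]|\ge|g^f(0)|
 -\int_{y+s\in H_\vs(y)}|u(y+s)||g_1^f(s)|\dd s-e_f(y),
\end{equation}
where $\int_\Omega\vt^2e_f^2\le C_f\eta M$.
\end{proposition}

\begin{proof}
Apply Proposition~\ref{prop:field} with
\[
 \mathcal A=\vt^2\Lambda^{-4}+\eta T^*T,\qquad\rho=\lfloor\eta M\rfloor.
\]
Let $Y$ be the image under $T^*$ of the span of the first $\rho$ right
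singular vectors of $RT^*$. Take $\delta$ and $1/m$ small in terms of
$\Omega$ and $\eta$. Then \eqref{eq:energy} gives
\[
 \|\vt\Lambda^{-2}\tau^\circ\|^2+\|\sigma_0\|^2+|q(u)|\le C\eta M,
 \qquad\|T\tau^\circ\|^2\le CM.
\]
The spectral theorem gives $\|\tilde u\|_{H^1}^2\le4|q(u)|$. By the
choice of $Y$ and Lemma~\ref{lem:chord}(c),
$\eta\|RT^*T\tau^\circ\|\le C\|T\tau^\circ\|$. Using \eqref{eq:close} and
Lemma~\ref{lem:chord}(a),(b), we obtain the first bound in
\eqref{eq:bounds} and
\begin{equation}\label{eq:chord-errors}
 \|R\sigma\|^2+\|T\tau\|^2\le CM,\qquad
 \|R_{f,\vs}\sigma\|^2\le C_f\eta M\quad(f\in\mathcal F).
\end{equation}
On the boundary, $|[\Psi,g]|=|P_mg|$ lies between $|g|-|\Lambda g|/m$ and
$|g|$. Integrating \eqref{eq:horizontal} over $H_\vs(y)$ proves \eqref{eq:ray}.

It remains to bound $U=\vt u$. On a chord $I$ of $\Omega$ parallel to the
$x_j$-axis, put $u^{(j)}=\check p_j*(u1_I)$. Integrate
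\eqref{eq:horizontal} with $f=f_1$, and \eqref{eq:vertical}, over whole
chords. This gives
\[
 \vt|u^{(1)}|\le C\vt+|R\sigma|,\qquad\vt|u^{(2)}|\le C\vt+|T\tau|,
\]
so $\|\vt u^{(j)}\|^2\le CM$ by \eqref{eq:chord-errors}.

At the ends of $I$ we have $|U|\le\sqrt2$. We claim that
\begin{equation}\label{eq:one-chord}
 r_j^2\|U\|_I^2\le\bigl(\|\partial_jU\|_I+C\|\vt\|_I\bigr)^2
 +r_j^2\langle\check p_j*(U1_I),U\rangle_I.
\end{equation}
If $|I|\le1/2$, this follows from
$\|U\|_I\le|I|\|\partial_jU\|_I+\sqrt{2|I|}$. If $|I|>1/2$, then
$\|\vt\|_I\ge c$. Integration by parts gives
$|\xi||\widehat{U1_I}|\le|\widehat{1_I\partial_jU}|+2\sqrt2$, and we
apply Plancherel's theorem on $|\xi|\ge r_j$.

Since $|\vt(x)/\vt(y)-1|\le C'\kappa(1+|x-y|)^3$, we have
\[
 \|\check p_j*(U1_I)-\vt u^{(j)}\|_I\le C'\kappa\|U\|_I.
\]
Here and below $C'$ is independent of $\kappa$. Integrate
\eqref{eq:one-chord} over the chords and add the two directions:
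\[
 (r_1^2+r_2^2-C'\kappa)\|U\|^2\le\|\nabla U\|^2+C\bigl(M+\sqrt M\|U\|_{H^1}\bigr).
\]
On the other hand,
\[
 \|\nabla U\|^2=4\|U\|^2+\|u\nabla\vt\|^2+\Re q(u,\vt^2u)
 \le(4+9\kappa^2)\|U\|^2+C\sqrt M\|U\|_{H^1}.
\]
Fix $\kappa$ so that $r_1^2+r_2^2-C'\kappa>4+9\kappa^2$. Then
$\|U\|_{H^1}^2\le CM$, which completes \eqref{eq:bounds}.
\end{proof}

Put $a=|\Lambda^{-2}\Psi|$, using the components $n\ge1$. Then $a\le2$ on
the boundary, and $|\nabla\Lambda^{-2}\Psi|\le C(a+|u|+e)$ by
\eqref{eq:residual}. Gronwall's inequality on the arcs of circles
centered at $b\notin\Omega$ gives
\begin{equation}\label{eq:local}
 \|\Lambda^{-2}\Psi\|^2_{H^1(\Omega\cap B(b,t))}
 \le C_t\int_{\Omega\cap B(b,t)}\bigl(1+|u|^2+e^2\bigr).
\end{equation}

\subsection{The thin part of the domain}

\begin{lemma}\label{lem:thin}
There are absolute constants $t_0,\eta_1>0$ such that
$|\{t_0\le d<1\}|\ge cM$ whenever $\eta\le\eta_1$.
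\end{lemma}

\begin{proof}
By \eqref{eq:bounds} and \eqref{eq:local}, the squared $H^1$ norms of $u$
and $\Psi_1$ on $\{d<1\}$ are at most $CM$. Let $t\le1/4$. For a linear
combination $v$ of $u$ and $\Psi_1$, the function $|v|$ is constant on
the boundary. Apply \eqref{eq:circle} to $|v|$ minus that constant, and
polarize. Each entry $Z$ of the Gram matrix of $u,\Psi_1$, with boundary
value $Z_0$, then satisfies
\[
 \int_\Sigma|Z-Z_0|\le Ct\bigl(\sqrt{|\Sigma|M}+tM\bigr),\qquad\Sigma\subset\{d<2t\}.
\]
The entry $\langle\Psi_1,u\rangle$ vanishes on the boundary, and
\[
 \db\langle\Psi_1,u\rangle=|\Psi_1|^2-|u|^2+O\bigl(e(|u|+|\Psi_1|)\bigr).
\]
The boundary value of $|\Psi_1|^2-|u|^2$ is $1-\gamma=\pm1$. Integrating
against $\min\{1,(2-d/t)_+\}$ gives
\[
 A_\Omega(t)\le C(t+\sqrt\eta)M+C\sqrt{|\{t<d<2t\}|\,M}.
\]
For each integer $k\ge2$, one of the values $t=2^{-j}$, $k<j\le2k$,
satisfies $|\{t<d<2t\}|\le CM/k$. By \eqref{eq:M}, a large absolute $k$
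and a small $\eta$ give $A_\Omega(4^{-k})\le A_\Omega(1)/2$.
\end{proof}

\section{The limit at the wavelength scale}\label{sec:limit}

Suppose that Proposition~\ref{prop:main} fails. For one of the boundary
conditions, there are then domains $\Omega_j$ with $D_j\le\eta_jM_j$ and
$\eta_j\to0$. Take the fields of Proposition~\ref{prop:bounds} on
$\Omega_j$, and also on the rotated domains $i\Omega_j$. We describe the
limit of the first family, mostly omitting the index $j$. The second
family is treated in the same way and is used only at the end of
Section~\ref{sec:relation}.

\subsection{Choice of the origin and compactness}

Choose a dense sequence $f^{(k)}$ in $\mathcal F$, and put
\[
 Z_j=|u|^2+|\nabla u|^2+\eta_j^{-1}\Bigl(e^2
 +\sum_k2^{-k}C_{f^{(k)}}^{-1}e_{f^{(k)}}^2\Bigr).
\]
Then $\int\vt^2Z_j\le CM_j$. By Lemma~\ref{lem:thin}, the average of
$\int\vt^2Z_j(1+|x-y|)^{-3}\dd x$ over $y\in\{t_0\le d<1\}$ is bounded.
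Choose one point $y$ at which this integral is bounded for both
families, and move it to the origin. Since $\vt\ge c(1+|x|)^{-3}$,
\begin{equation}\label{eq:weighted}
 \int_{\Omega_j}(1+|x|)^{-9}Z_j\le C,\qquad t_0\le d(0)<1.
\end{equation}

Along a subsequence, the continua $\widehat\C\setminus\Omega_j$
converge in the Hausdorff metric of the sphere to a continuum
$K\cup\{\infty\}$, where $K\subset\C$ is nonempty and $0\notin K$. Put
$O=\C\setminus K$. From now on $d(x)=\dist(x,K)$.

By \eqref{eq:local} and \eqref{eq:weighted}, $u$ and $\Lambda^{-2}\Psi$ are
bounded in $H^1(\Omega_j\cap B(0,t))$ for every $t$. Choose a dense
sequence $\phi_k$ in $C_c^\infty(O)$. After a unitary change of $\HH$
depending on $j$, the vector $\int u\phi_k$ lies in the span of the
first $k$ basis vectors for $k\le j$. These vectors therefore converge
in norm along a subsequence. Since $e\to0$ in $L^2_\loc$, so do all the
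vectors $\int\Psi_n\phi$, $\phi\in C_c^\infty(O)$. Mollification and the
$H^1$ bounds now show that
\[
 \Psi_n\longrightarrow u_n\quad\text{strongly in }L^2_\loc(O;\HH)
 \text{ and weakly in }H^1_\loc(O;\HH).
\]
The limits satisfy \eqref{eq:ladder} and solve the Helmholtz equation.
Their gradients are square integrable on bounded subsets of $O$. Write
$\mathbf u=(u_n)_{n\ge1}$, and let $\omega$ equal $|u_0|$ on $O$ and
$\sqrt\gamma$ on $K$.

\begin{lemma}\label{lem:limit}
\leavevmode
\begin{enumerate}
\item[(a)] For $n,k\ge0$, extend $\langle u_n,u_k\rangle$ to $K$ by its
value in \eqref{eq:gram}. The extension is continuous and belongs to
$H^1_\loc(\C)$. Moreover $|u_n|\le C_tn^3$ on $O\cap B(0,t)$ for $n\ge1$.
\item[(b)] $\omega(x)\le C(1+|x|)^5$.
\item[(c)] For $x\in O$, $f\in\mathcal F$, and both values of $\vs$,
\[
 |[\mathbf u(x),g^f(0)]|\ge|g^f(0)|-\int_{\vs s>0}\omega(x+s)|g_1^f(s)|\dd s.
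\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $v_j$ be a fixed finite linear combination of the $\Psi_n$, or the
vector $\Lambda^{-3}\Psi$, and let $v$ be its limit on $O$. Subtract from
$|v_j|$ its constant boundary value and extend by zero. The resulting
functions $\xi_j$ are bounded in $H^1_\loc(\C)$. Let $\xi$ be a
subsequential limit.

Fix $b\in K$. On almost every circle about $b$, Fatou's lemma gives a
subsequence bounded in $H^1$ of the circle and converging uniformly to
$\xi$. The circle meets the complement of $\Omega_j$ for large $j$, so
it contains a zero of $\xi$. Thus $\xi$ satisfies the first inequality in
\eqref{eq:circle} at every $b\in K$. In particular, $\xi=0$ almost
everywhere on $K$. This determines $\xi$, so $\xi_j\to\xi$ in $L^2_\loc(\C)$.

For $x\in O$ with $d=d(x)\le1$, the same inequality and interior
estimates for $\nabla v$ give
\[
 |\xi(x)|\le C\|\nabla\xi\|_{L^2(B(x,3d))}+C\|\nabla v\|_{L^2(B(x,d))}.
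\]
The right side tends to zero with $d$, uniformly on bounded sets.
Hence $\xi$ is continuous, and (a) follows by polarization.

In $O$ we have $\Delta\omega\ge-4\omega$. By continuity,
$\omega_+=(\omega-\sqrt\gamma)_+$ satisfies
$\Delta\omega_+\ge-4(\omega_++\sqrt\gamma)$ in the whole plane. The local
maximum estimate and \eqref{eq:weighted} give (b).

For $f=f^{(k)}$, pass to the limit in \eqref{eq:ray}. The tail of the
integral is controlled by \eqref{eq:weighted} and the rapid decrease of
$g_1^f$. This gives (c) almost everywhere. Both sides are continuous in
$x$ and $f$, so it holds as stated.
\end{proof}

\subsection{The Neumann condition in the limit}

On a smooth boundary, the Neumann condition makes the vectors
$\partial u$ and $\db u$ parallel. This property survives in the limit.

\begin{lemma}\label{lem:wedge}
In the Neumann case, $u_{-1}(x)\wedge u_1(x)\to0$ as $d(x)\to0$,
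uniformly for $x$ in bounded subsets of $O$.
\end{lemma}

\begin{proof}
Constants here may depend on the bounded set. Fix $x$ with $d=d(x)$
small. For large $j$, the complement of $\Omega_j$ contains a continuum
of diameter at least $d$ inside $\overline{B(x,4d)}$. Since
$\Omega_j\supset B(0,t_0)$, the domain $\Omega_j$ lies in the unbounded
component of the complement of this continuum. Map that component
conformally to the unit disk by $\psi_j(z)=c_j/z+O(z^{-2})$. Koebe's
theorem gives $|c_j|\ge d/4$. Put
\[
 \varphi_j(z)=\frac1{z-x}-\frac{\psi_j(z)}{c_j}.
\]
On $\Omega_j\setminus B(x,d/4)$ we have $|\varphi_j|\le Cd|z-x|^{-2}$ by
Cauchy's estimates, and $\nabla\varphi_j$ is bounded in $L^2$ uniformly in $j$.

Let $\theta$ be a standard radial cutoff that equals one on
$d/2\le|z-x|\le1$ and is supported in $d/4\le|z-x|\le2$. Put
$\widehat\Psi=\Psi_1/\max\{1,|\Psi_1|\}$. The functions
$v=\theta\bar\varphi_j\widehat\Psi$ are bounded in $H^1(\Omega_j;\HH)$. Test
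the equation defining $\tilde u$ with the conjugates of the components
of $v$, and antisymmetrize. This gives
\[
 \int_{\Omega_j}\bigl(\db u\wedge\partial v+\partial u\wedge\db v-2u\wedge v\bigr)
 \longrightarrow0.
\]
Since $\sigma_0=0$, we have $\partial u\wedge\widehat\Psi=0$. Also
$\partial\bar\varphi_j=0$ away from $x$. Therefore
\begin{equation}\label{eq:wedge}
 \Bigl|\int_{\Omega_j}(\db u\wedge\widehat\Psi)\,\bar\varphi_j\,\partial\theta\Bigr|
 \le C\int_{\Omega_j}\theta|\varphi_j|\bigl(|\nabla u||\nabla\Psi_1|+|u|\bigr)+o(1).
\end{equation}

By \eqref{eq:residual} and the proof of Lemma~\ref{lem:limit}, both
$|u|$ and $|\nabla\Psi_1|$ are bounded on $\Omega_j\cap B(x,2)$ by a
constant plus a function tending to zero in $L^2$. The Caccioppoli
inequality, with a logarithmic cutoff between the radii $d^{1/2}$ and
$d^{1/4}$, consequently gives
\[
 \limsup_j\int_{\Omega_j\cap B(x,\sqrt d)}|\nabla u|^2\le\frac C{\log(1/d)}.
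\]
We also have $\|\theta\varphi_j\|_1\le Cd\log(1/d)$ and
$\|\theta\varphi_j\|_2\le C$, while the $L^2$ norm outside $B(x,\sqrt d)$
is at most $C\sqrt d$. Thus the upper limit of the right side of
\eqref{eq:wedge} is $O((\log(1/d))^{-1/2})$.

On the left side, the outer annulus contributes $O(d)$. On the inner
annulus, pass to the limit along a subsequence on which $\varphi_j$
converges. The limit $F$ of $\db u\wedge\widehat\Psi$ satisfies
$|\partial F|\le C(1+|\nabla u_0|)$ in $B(x,d/2)$. By the Cauchy--Pompeiu
formula and interior estimates, the inner annulus contributes
$\pi F(x)+O(d+\|\nabla u_0\|_{L^2(B(x,d))})$. Hence $F(x)\to0$ as $d\to0$.
Since $|u_1|\to1$, the lemma follows.
\end{proof}

\section{Reflection and completion of the proof}\label{sec:relation}

Let $G$ be the component of $O$ containing the origin, and let
$\partial G\subset K$ be its boundary in $\C$. Since $K\cup\{\infty\}$ is
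connected, the following classical facts apply~\cite[Chapter~III]{GM}.
\begin{enumerate}
\item[(P1)] Let $B$ be a disk centered on $\partial G$. A subharmonic
function on $G\cap B$ that tends to $-\infty$ on $\partial G\cap B$ is
identically $-\infty$. Indeed, its extension by $-\infty$ is subharmonic
in $B$, and a nondegenerate continuum is not polar.
\item[(P2)] If $v\ge0$ is continuous and subharmonic in $B(x,t)$ and
vanishes on $K$, then $v(x)\le C(d(x)/t)^{1/2}\sup_{B(x,t)}v$. This is
Beurling's projection estimate.
\end{enumerate}

\subsection{A linear relation among the derivatives}

Put $l=0$ in the Dirichlet case and $l=-1$ in the Neumann case.
Identify a square-summable sequence $(c_k)_{k\ge0}$ with the element
$c(\zeta)=\sum c_k\zeta^k$ of the Hardy space $H^2$, and define
\[
 \Theta(x)c=\sum_{k\ge0}c_ku_{l+k}(x),\qquad x\in G.
\]

\begin{lemma}\label{lem:riesz}
Each $\Theta(x)$ is bounded, has closed range, and has a
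finite-dimensional kernel. The family $\Theta(x)e^{-x\zeta}$ is
antiholomorphic. As $x$ approaches a point of $\partial G$, the Gram
matrix of $(u_n(x))_{n>l}$ converges in operator norm to its boundary
value. In the Neumann case, $|u_{-1}|\le Cd^{-1/4}$ near each such point.
\end{lemma}

\begin{proof}
Let $x+t\nu$, $0\le t<d(x)$, be the segment to a nearest point of $K$,
with $|\nu|=1$. For a finitely supported $g\in\ell^2$, solve
\[
 g_n'=\nu g_{n+1}-\bar\nu g_{n-1}\quad(n\ge1),\qquad g_0=0,\qquad g(0)=g.
\]
This flow is unitary, and $g_n(t)$ decreases rapidly in $n$. By
\eqref{eq:ladder}, the derivative of $[\mathbf u(x+t\nu),g(t)]$ is
$-\bar\nu\bar g_1u_0$. By Lemma~\ref{lem:limit}(a), its norm tends to
$|g|$ as $t\to d(x)$. Hence
\begin{equation}\label{eq:riesz}
 \bigl||[\mathbf u(x),g]|-|g|\bigr|\le\int_0^{d(x)}\omega(x+t\nu)|g_1(t)|\dd t.
\end{equation}
The map $g\mapsto g_1(\cdot)\in C[0,d(x)]$ is compact and has norm at
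most one. This proves the first assertion, with locally uniform bounds.
It also proves the norm convergence of the Gram matrix for $n\ge1$. The
relation $\partial u_n=u_{n+1}$ gives $\partial(\Theta e^{-x\zeta})=0$.

In the Neumann case, put $y_n=\langle u_n,u_0\rangle$. Then
$\db y_n=-y_{n-1}+\langle u_n,u_1\rangle$ in $O$. Since \eqref{eq:riesz}
holds throughout $O$, the right side is bounded in $\ell^2$ on bounded
sets. For $n\ge1$, the zero extension of $y_n$ lies in $H^1_\loc(\C)$.
Elliptic regularity for $\db$, applied to finite combinations of the
$y_n$, shows that $(y_n)_{n\ge1}$ is locally H\"older continuous with
values in $\ell^2$. So it tends to zero in norm at $K$, which completes
the assertion about the Gram matrix.

The same argument gives $y_1\in W^{1,8}_\loc(\C)$. Now
$\langle u_1,u_{-1}\rangle=y_2-\partial y_1$, and Lemma~\ref{lem:wedge}
shows that $u_{-1}\in L^8$ near a boundary point. Interior estimates give
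$|u_{-1}|\le Cd^{-1/4}$.
\end{proof}

\begin{lemma}[The reflection relation]\label{lem:relation}
There is a unique smooth function $w:G\to\C$ with $\partial w=-1$ that
tends to zero at every point of $\partial G$. For each $x\in G$ there
are $\beta_0,\beta_1\in\C$ with $|\beta_0|+|\beta_1|=1$ and
\begin{equation}\label{eq:relation}
 \Theta(x)\bigl(e^{w(x)\zeta}(\beta_0+\beta_1\zeta^2)\bigr)=0.
\end{equation}
\end{lemma}

\begin{proof}
Uniqueness follows from (P1), applied to the logarithm of the modulus
of the difference of two solutions.

Work first in $G\cap B$, where $B$ is a small disk centered on
$\partial G$. By Lemma~\ref{lem:riesz}, $(u_n)_{n>l}$ is a Riesz basis of
its closed span $\mathcal S(x)$, with uniform bounds. Let $F=\Theta c$,
with $c_0=1$, be the component of $u_l$ orthogonal to $\mathcal S$. Both
$F$ and $c$ are smooth. Lemmas~\ref{lem:limit}(a) and~\ref{lem:wedge}
show that $F\to0$ at the boundary.

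The vector $\partial F=\Theta(\partial c+\zeta c)$ lies in $\mathcal S$.
Differentiating $\langle F,u_n\rangle=0$ for $n>l$ gives
\[
 \langle\partial F,u_n\rangle=\langle F,u_{n-1}\rangle=\delta_{n,l+1}|F|^2.
\]
Hence $|\partial F|\le C|F|^2$. Differentiating
$\langle F,\partial F\rangle=0$ gives
$\langle F,\partial\db F\rangle=-|\partial F|^2$. Where $F\ne0$, it follows that
\[
 \partial\db\log|F|^2
 =\frac{|\db F|^2-|\partial F|^2}{|F|^2}-\frac{|\langle F,\db F\rangle|^2}{|F|^4}
 \ge-C.
\]
By (P1), applied to $\log|F|^2+C|x|^2$, we have $F=0$ in $G\cap B$. Thus
$\ker\Theta$ is spanned by $c$, and $\partial c=-\zeta c$.

Put $w=c_1$. Then $\partial w=-1$, and $e^{-w\zeta}c$ is antiholomorphic.
Its first two coefficients are $1$ and $0$. As $x$ approaches the boundary,
\[
 c=1-\chi\zeta^2+o(1)\quad\text{in }H^2,
\]
where $\chi=0$ in the Dirichlet case and
$\chi=\langle u_{-1},u_1\rangle/|u_1|^2$ in the Neumann case. In
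particular $w\to0$. Since $w$ is harmonic, (P2) gives $|w|\le Cd^{1/2}$ in
a smaller disk, so $\chi w\to0$ by Lemma~\ref{lem:riesz}. All the
coefficients of $e^{-w\zeta}c$ of degree at least three therefore tend to
zero at the boundary. They vanish by (P1). Consequently, near $\partial G$,
the kernel of $\Theta e^{-x\zeta}$ is spanned by
\begin{equation}\label{eq:kernel}
 e^{Z\zeta}(1+\beta\zeta^2),\qquad Z=x+w,
\end{equation}
where $Z$ and $\beta$ are antiholomorphic.

We continue this relation through $G$. Near any point, restrict
$\Theta e^{-x\zeta}$ to a complement of its kernel at that point. The
restriction has an antiholomorphic left inverse. This reduces the
kernel equation to a linear system with antiholomorphic coefficients
in finitely many unknowns. Since $G$ is connected, the kernel has
dimension one outside a discrete set. Cramer's rule, after removal of
common zeros, gives near every point a nowhere vanishing
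antiholomorphic solution $v(x)\in H^2$.

The quotient $v/v_0$ is antimeromorphic on $G$. By the identity theorem
it has the form \eqref{eq:kernel}, with $Z=v_1/v_0$ and
$\beta=v_2/v_0-Z^2/2$. Fix $0<|\zeta|<1$ with $1+\beta\zeta^2\not\equiv0$.
Then $e^{Z\zeta}$ is antimeromorphic, so $Z$ has no poles. The function
$w=Z-x$ has the required properties.
\end{proof}

The conjugate of $x+w(x)$ is a Schwarz function of $G$. For a
half-plane, $x+w(x)$ is the mirror image of $x$.

\subsection{Transport of the relation}

\begin{lemma}\label{lem:direction}
Let $x_k\in G$ and $W_k=|w(x_k)|$ satisfy
\begin{equation}\label{eq:points}
 W_k\to\infty,\qquad|x_k|\le CW_k^2,\qquad d(x_k)\ge c/W_k.
\end{equation}
Then $|\Re w(x_k)|<|\Im w(x_k)|$ for all large $k$.
\end{lemma}

\begin{proof}
Omit $k$, and suppose that $|\Re w|\ge|\Im w|$. Put $\vs=-\sgn\Re w$.
With $\zeta=ie^{-i\alpha}$, write the relation \eqref{eq:relation} as
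\[
 \sum_{n\ge l}\phi_nu_n(x)=0,\qquad
 \phi(\alpha)=\sum_{n\ge l}\phi_n\zeta^n=\zeta^le^{w\zeta}(\beta_0+\beta_1\zeta^2).
\]
Here $w\zeta=We^{-i(\alpha-\alpha_*)}$, where $-\vs\sin\alpha_*\ge2^{-1/2}$.
Fix a smooth cutoff $\theta$, with values in $[0,1]$, that is supported
in $\{-\vs\sin\alpha>1/2\}$ and equals one where $-\vs\sin\alpha\ge3/5$. Set
\[
 f_+=\theta\bar\phi,\qquad f(\alpha)=f_+(\alpha)-f_+(-\alpha).
\]
Then $f\in\mathcal F$ and $g_n^f(s)=h_n^{f_+}(s)-(-1)^nh_{-n}^{f_+}(s)$. We
estimate the three terms in Lemma~\ref{lem:limit}(c).

First, $|(1-\theta)\phi|\le e^{(1-c)W}$, and the coefficients $\phi_n$
with $n\le0$ are $O(W)$. Hence
\begin{equation}\label{eq:approx}
 \overline{g^f(0)}=(\phi_n)_{n\ge1}+O(e^{(1-c)W})\quad\text{in }\ell^2.
\end{equation}
Integration over $|\alpha-\alpha_*|<W^{-1/2}$ gives
$\|\phi\|^2\ge ce^{2W}W^{-3/2}$. Thus $|g^f(0)|\ge ce^W/W$.

Next, Lemma~\ref{lem:limit}(b), interior estimates, and
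\eqref{eq:points} bound $|u_0(x)|$ and $|u_{-1}(x)|$ by a power of $W$. By
\eqref{eq:riesz}, the norm of $g\mapsto[\mathbf u(x),g]$ has a bound of
the same kind. The relation and \eqref{eq:approx} therefore give
\[
 |[\mathbf u(x),g^f(0)]|\le CW^Ce^{(1-c)W}.
\]

Finally, let $\vs s\ge0$. The conjugates of $h_1^{f_+}(s)$ and
$h_{-1}^{f_+}(s)$ are integrals of $\theta e^S$ times bounded
trigonometric polynomials of bounded degree, where
$S=w\zeta-2is\cos\alpha$. On the support of $\theta$,
\[
 |S'|=\bigl|We^{-i(\alpha-\alpha_*)}+2|s\sin\alpha|\bigr|\ge c(W+|s|),
\]
because $|\alpha-\alpha_*|\le7\pi/12$ there. All derivatives of $S$ are
$O(W+|s|)$, and $|e^S|\le e^W$. Repeated integration by parts gives
$|g_1^f(s)|\le C_pe^W(W+|s|)^{-p}$ for every $p$. The integral in
Lemma~\ref{lem:limit}(c) is thus $O(e^WW^{-2})$.

For large $W$, these three estimates contradict Lemma~\ref{lem:limit}(c).
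\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
We first find points satisfying \eqref{eq:points}. Extend $w$ by zero.
Then $|w|$ is continuous, subharmonic in $\C$, and not identically zero.
By (P2), for every large $t$ there is a point $y$ with $|y|\le2t$ and
$|w(y)|\ge c\sqrt t\ge1$.

Choose $x\in B(y,1)$ to maximize $(1-|x-y|)|w(x)|$. Put $W=|w(x)|$ and
$s=(1-|x-y|)/2$. Then $W\ge c\sqrt t$, $s\ge1/(2W)$, and $|w|\le2W$ on
$B(x,s)$. A second use of (P2) gives $d(x)\ge cs$. Letting $t\to\infty$
produces the required sequence $x_k$.

By Lemma~\ref{lem:direction}, $|\Re w(x_k)|<|\Im w(x_k)|$ for large $k$.
Now use the fields on $i\Omega_j$. Their limit domain is $iG$. By the
uniqueness in Lemma~\ref{lem:relation}, the associated function takes
the value $iw(x)$ at $ix$. Lemma~\ref{lem:direction}, applied at the
points $ix_k$, gives $|\Im w(x_k)|<|\Re w(x_k)|$. This contradiction
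proves the proposition.
\end{proof}

\section{Annular sectors and the scope of optimality}\label{sec:sector}

\begin{proof}[Proof of Corollary~\ref{cor:sector}]
Every annular sector, including the slit sector with $\beta=2\pi$,
satisfies the hypotheses of both main theorems. Let $L$ and $h$ be the
larger and the smaller of the numbers $\beta R$ and $R-r$. Then
$|S|\le Lh$ and $P\le4L$. The layers along the outer arc and along one
radial side give
\[
 A_S(t)\ge\tfrac12L\min\{t,h\}.
\]
If $h\sqrt E\ge1/2$, then $EA_S(E^{-1/2})\ge P\sqrt E/16$, and the main
theorems give the assertion.

Suppose that $h\sqrt E<1/2$. The angular Poincar\'e inequality gives
$\lambda_1\ge\pi^2/(\beta R)^2$. Since $\pi/\beta\ge1/2$, the radial
substitution $u=s^{-1/2}v$ gives $\lambda_1\ge\pi^2/(R-r)^2$, as
in~\cite[Section~3]{DS}. So the Dirichlet count vanishes.

For the Neumann count, we claim that $N_S^<(E)\ge L\sqrt E/(4\pi)$. If
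$L\le4\pi h$, the constant mode suffices. If $L=\beta R>4\pi h$, then
$r>R/2$, and the trials $\cos(n\pi\theta/\beta)$, $0\le n\le k$, give
$\mu_k\le(2\pi k/L)^2$. If $L=R-r$, use radial tent functions on $k+1$
equal subintervals to get $\mu_k\le12(k+1)^2/L^2$. In the last two cases
$\mu_k\le(7k/L)^2$ for all $k\ge0$, which proves the claim. Since
$|S|E<L\sqrt E/2$, the count exceeds its area term by more than
$P\sqrt E/(32\pi)$.
\end{proof}

Dai and Sun proved \eqref{eq:weyl} for every annular
sector~\cite[Section~6]{DS}, so neither coefficient in \eqref{eq:DS} can
exceed $P/|S|$. The best coefficients therefore lie between $c_1P/|S|$
and $P/|S|$. By comparison, the ratio of their explicit coefficients to
$P/|S|$ tends to zero as $\beta\to0$. For their Neumann coefficient,
this ratio also tends to zero as $R/r\to\infty$. Their low-index
example shows that $c_1=1$ is impossible.

For a square, both $|\Omega|\lambda_k$ and $|\Omega|\mu_k$ equal
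$4\pi k+O(\sqrt k)$. The order $\sqrt k$ in the main theorems is thus
optimal. More generally, on every piecewise smooth domain satisfying
\eqref{eq:weyl}, our corrections are asymptotically the fraction $c_0$
of the true remainder.

\section{Products and further questions}\label{sec:products}

Laptev's product argument~\cite{Laptev} preserves the correction. Write
$\omega_n$ for the volume of the unit ball in $\R^n$.

\begin{corollary}
Let $\Omega$ satisfy the hypotheses of Theorem~\ref{thm:D} or
Theorem~\ref{thm:N}, and let $\Omega'\subset\R^n$ be a bounded Lipschitz
domain. For $E>0$, the quantity
\[
 \frac{\omega_{n+2}|\Omega'|}{(2\pi)^{n+2}}
 \Bigl(|\Omega|\mp c_0A_\Omega(E^{-1/2})\Bigr)E^{1+n/2}
\]
is an upper bound for $N^{\mathrm D}_{\Omega\times\Omega'}(E)$ or a lower
bound for $N^<_{\Omega\times\Omega'}(E)$, respectively.
\end{corollary}

\begin{proof}
Let $\nu_j$ be the eigenvalues of $\Omega'$. Apply the main theorems at
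the positive energies $E-\nu_j$, and use the monotonicity of $A_\Omega$.
It remains to compare $(4\pi)^{-1}\sum_j(E-\nu_j)_+$ with
$(2\pi)^{-n-2}\omega_{n+2}|\Omega'|E^{1+n/2}$. The first is at most the
second for Dirichlet conditions, and at least the second for Neumann
conditions, by the Berezin and Kr\"oger inequalities~\cite{Laptev}.
\end{proof}

We have not determined a numerical value of $c_0$, or the best
constants in front of $\sqrt k$. An effective constant would require
quantitative versions of Sections~\ref{sec:limit}
and~\ref{sec:relation}. Multiply connected domains are not covered,
because the index count in Section~\ref{sec:index} uses a single
boundary curve.

\appendix
\section{Estimates for the chord operators}\label{sec:appendix}

We use the weak-type bound for triangular truncation due to Matsaev and
Gohberg--Krein; see~\cite[Chapter~III]{GK} and~\cite[Theorem~2.5]{AJPR}.
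If $\mathcal K(y,y')$ is the kernel of a trace-class operator on
$L^2(\Omega)$ and $a,a'$ are bounded real measurable functions, then
\begin{equation}\label{eq:weak}
 s_j\bigl(1_{\{a(y)<a'(y')\}}\mathcal K\bigr)\le C\|\mathcal K\|_{\mathfrak S_1}/j,
 \qquad j\ge1,
\end{equation}
with an absolute constant. For step functions $a,a'$ this is a block
triangular truncation. The general case follows by approximation in
the Hilbert--Schmidt norm.

\begin{proof}[Proof of Lemma~\ref{lem:chord}]
Each $f\in\mathcal F\cup\{f_1\}$ vanishes near the zeros of $\sin\alpha$.
Let $f^\vs$ be its part supported in $\{\vs\sin\alpha<0\}$. The phase in
$h_n^f(s)$ has derivative $-n-2s\sin\alpha$. Put $g_n^f=0$ for $n\le0$.
For $\vs s\ge0$ and every $p$, integration by parts gives
\begin{equation}\label{eq:decay}
 \begin{aligned}
 |g_n^f(s)-h_n^{f^\vs}(s)|&\le C_{f,p}(1+|n|+|s|)^{-p}
   &&\text{for all }n\in\mathbb Z,\\
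 |h_n^{f^\vs}(s)|&\le C_{f,p}(1+|n|+|s|)^{-p}
   &&\text{unless }c|s|\le n\le3|s|.
 \end{aligned}
\end{equation}
The same estimates hold for $\tilde g(t)$ when $\vs't\ge0$, with the part
$f_2^{\vs'}$ of $f_2$ supported in $\{\vs'\cos\alpha>0\}$. Thus both
vectors satisfy $|\Lambda^{-2}g(s)|\le C_f(1+|s|)^{-2}$ and
$|\Lambda g(s)|\le C_f(1+|s|)$, and their first components decrease
rapidly. Schur's test on each line proves (a).

Put $s=y_1'-y_1$ and $t=y_2-y_2'$. The kernel of $R_{f,\vs}T^*$ is the sum
over $\vs'\in\{1,-1\}$ of
\[
 \vt(y)\vt(y')\,I(y,y')\,[\tilde g(t),g^f(s)],\qquad
 I=1_{\{H_\vs(y)\cap V_{\vs'}(y')\ne\emptyset\}}.
\]
It is bounded, so the operator is compact. Where $I=1$,
\eqref{eq:decay} and Parseval's identity give
\[
 [\tilde g(t),g^f(s)]=k(y-y')+O_f\bigl((1+|y-y'|)^{-3}\bigr),
\]
with
\[
 k(x)=\frac1{2\pi}\int_0^{2\pi}f_2^{\vs'}\,\overline{f^\vs}\,
 e^{2i(x_1\cos\alpha+x_2\sin\alpha)}\dd\alpha.
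\]
By Schur's test, the error defines an operator of norm at most $C_f$.
For $f\in\mathcal F$ the two supports are disjoint, so $k=0$. This proves (b).

Now let $f=f_1$. The kernel $\mathcal K=\vt(y)k(y-y')\vt(y')$ is an
integral of rank-one kernels, so $\|\mathcal K\|_{\mathfrak S_1}\le CM$.
The density in $k$ vanishes near both coordinate axes. Integration by
parts therefore gives
\[
 |k(y-y')|\le C\bigl(1+\min\{|s|,|t|\}\bigr)^3(1+|y-y'|)^{-3}.
\]
On the set $\Sigma=\{\min\{|s|,|t|\}\le d(y)+d(y')\}$, the weights absorb
the first factor. Hence $|\mathcal K|\le C(1+|y-y'|)^{-3}$ on $\Sigma$.

Join a nearest boundary point to $y$ by a segment, and continue along
$H_\vs(y)$ to the boundary. Let $a_0(y)$ and $a_1(y)$ be the boundary
parameters of the two ends of this path. Define $a_0'(y')$ and
$a_1'(y')$ in the same way from $V_{\vs'}(y')$. For almost every pair
outside $\Sigma$, the two paths have no common endpoint, and they can
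meet only where the horizontal and vertical segments cross. Since
$\Omega$ is a topological disk, their intersection number is determined
by the order of the endpoints. Up to a fixed sign, it follows that
\[
 I(y,y')=\sum_{n,n'\in\{0,1\}}(-1)^{n+n'}1_{\{a_n(y)<a'_{n'}(y')\}}
 \quad\text{a.e. outside }\Sigma.
\]
Thus $I\mathcal K$ is a signed sum of four triangular truncations of
$\mathcal K$, plus an operator of norm at most $C$. The bound
\eqref{eq:weak} and the inequality
$s_{j+j'-1}(A+B)\le s_j(A)+s_{j'}(B)$ prove (c).
\end{proof}

\begin{thebibliography}{99}
\bibitem{AJPR} A.~B. Aleksandrov, S. Janson, V.~V. Peller, and R. Rochberg,
\emph{An interesting class of operators with unusual Schatten--von Neumann behavior},
arXiv:math/0103028.
\bibitem{Baur} M. Baur, \emph{Exact Weyl formula for rectifiable Jordan domains},
arXiv:2612.01944.
\bibitem{BS} A. B\"ottcher and B. Silbermann, \emph{Analysis of Toeplitz Operators},
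2nd ed., Springer, 2006.
\bibitem{DS} G. Dai and Y. Sun, \emph{Quantitative P\'olya inequalities for annular
sectors}, arXiv:2610.19461.
\bibitem{FLPS} N. Filonov, M. Levitin, I. Polterovich, and D.~A. Sher,
\emph{P\'olya's conjecture for Euclidean balls}, Invent. Math. \textbf{234} (2023), 129--169.
\bibitem{Pauli} S. Fournais, R.~L. Frank, M. Goffeng, A. Kachmar, and M. Persson Sundqvist,
\emph{Counting negative eigenvalues for the magnetic Pauli operator},
Duke Math. J. \textbf{174} (2025).
\bibitem{GM} J.~B. Garnett and D.~E. Marshall, \emph{Harmonic Measure},
Cambridge University Press, 2005.
\bibitem{GLW} L. Geisinger, A. Laptev, and T. Weidl, \emph{Geometrical versions of improved
Berezin--Li--Yau inequalities}, J. Spectr. Theory \textbf{1} (2011), 87--109.
\bibitem{GK} I.~C. Gohberg and M.~G. Krein, \emph{Theory and Applications of Volterra
Operators in Hilbert Space}, American Mathematical Society, 1970.
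\bibitem{Ivrii} V.~Ya. Ivrii, \emph{Second term of the spectral asymptotic expansion of the
Laplace--Beltrami operator on manifolds with boundary}, Funct. Anal. Appl.
\textbf{14} (1980), 98--106.
\bibitem{IvriiPlane} \emph{Ivrii's conjecture and the two-term Weyl law in the plane},
preprint, arXiv:2612.30032.
\bibitem{Kellner} R. Kellner, \emph{On a theorem of P\'olya}, Amer. Math. Monthly
\textbf{73} (1966), 856--858.
\bibitem{KVW} H. Kova\v r\'ik, S. Vugalter, and T. Weidl, \emph{Two-dimensional
Berezin--Li--Yau inequalities with a correction term}, Comm. Math. Phys.
\textbf{287} (2009), 959--981.
\bibitem{Laptev} A. Laptev, \emph{Dirichlet and Neumann eigenvalue problems on domains in
Euclidean spaces}, J. Funct. Anal. \textbf{151} (1997), 531--545.
\bibitem{Polya} G. P\'olya, \emph{On the eigenvalues of vibrating membranes},
Proc. London Math. Soc. (3) \textbf{11} (1961), 419--433.
\bibitem{Shapiro} H.~S. Shapiro, \emph{The Schwarz Function and Its Generalization to
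Higher Dimensions}, Wiley, 1992.
\bibitem{TWD} Q. Tang and Z. Wang, \emph{Strict Dirichlet P\'olya inequality for simply
connected planar domains}, arXiv:2610.13139.
\bibitem{TWN} Q. Tang and Z. Wang, \emph{Strict Neumann P\'olya inequality for simply
connected planar Lipschitz domains}, arXiv:2612.14211.
\bibitem{Vekua} I.~N. Vekua, \emph{New Methods for Solving Elliptic Equations},
North-Holland, 1967.
\end{thebibliography}
\end{document}
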